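\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sol}{\mathrm{Sol}}

\title{Twisted conjugacy in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an algorithm which, from a finite presentation of a hyperbolic group $G$, an automorphism $\varphi$ and two
elements $u,v\in G$, decides whether $u$ and $v$ are $\varphi$-twisted conjugate, and finds generators for the fixed
subgroup of $\varphi$. The group may have torsion and any number of ends. We also solve the conjugacy problem and the
simultaneous conjugacy problem in every hyperbolic-by-cyclic group $G\rtimes\Z$.
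\end{abstract}

\section{Introduction}

Two elements $u,v$ of a group $G$ are \emph{$\varphi$-twisted conjugate}, for $\varphi\in Aut(G)$, when
$v=\varphi(x)^{-1}ux$ for some $x\in G$. The \emph{twisted conjugacy problem} asks for an algorithm recognizing this
relation, with $\varphi$ as part of the input. A subgroup $A\leqslant Aut(G)$ is \emph{orbit decidable} when one can
decide, given $u$ and $v$, whether some element of $A$ sends $u$ to a conjugate of $v$. Together, these two problems
govern conjugacy in extensions of $G$.

\begin{theorem}[Bogopolski, Martino, Ventura~\cite{BMV}]\label{ses}
Let $1\to G\to E\to H\to 1$ be an exact sequence of finitely presented groups, where $G$ has solvable twisted conjugacy
problem and $H$ is torsion-free hyperbolic. Then $E$ has solvable conjugacy problem if and only if the subgroup of
$Aut(G)$ induced by conjugation in $E$ is orbit decidable.
\end{theorem}

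The twisted conjugacy problem was solved for free groups in~\cite{BMMV}, by means of an algorithm for fixed
subgroups~\cite{BM}. Combined with Brinkmann's work on orbits~\cite{Bri}, this solved the conjugacy problem in
free-by-cyclic groups. Virtually free and virtually surface groups were dealt with in~\cite{BMV}, where the case of a
general hyperbolic group was left open. Recently, Martino~\cite{Mar} has solved the conjugacy problem in cyclic
extensions of one-ended hyperbolic groups. For arbitrary hyperbolic groups one has the following finiteness theorem,
which does not come with an algorithm.

\begin{theorem}[Neumann~\cite{Neu}]\label{neumann}
The fixed subgroup of an automorphism of a hyperbolic group is quasiconvex. In particular it is finitely generated and
hyperbolic.
\end{theorem}

We settle the general case. In the following statements, $G$ is given by a finite presentation and $\varphi$ by the
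images of the generators, and both are part of the input.

\medskip
\noindent\textbf{Theorem~\ref{tcp}.} \emph{The twisted conjugacy problem is solvable in every hyperbolic group $G$.
Moreover, one can compute a finite generating set of the fixed subgroup of any $\varphi\in Aut(G)$.}

\medskip
\noindent\textbf{Theorem~\ref{cp}.} \emph{For every hyperbolic group $G$ and every $\varphi\in Aut(G)$, the conjugacy
problem and the simultaneous conjugacy problem are solvable in $G\rtimes_\varphi\Z$, and centralizers of elements are
finitely generated and computable.}
\medskip

Our starting point is an idea of Gonz\'alez-Meneses and Ventura~\cite{GV}. To study twisted conjugacy in braid groups
for the involution $\varepsilon$ inverting the generators, they use the map $u\mapsto\varepsilon(u)u$. It turns twisted
conjugations into ordinary ones, where a convexity theorem is available. We use the \emph{norm}
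$$
u\longmapsto \varphi^{k-1}(u)\cdots\varphi(u)\,u,
$$
which turns $\varphi$-twisted conjugations into $\varphi^k$-twisted ones. By Theorem~\ref{neumann}, the information lost
in this way is an ordinary conjugacy problem in another hyperbolic group. So we may replace $\varphi$ by a power as
often as we like. This is what makes the structure theory of automorphisms usable, since its statements hold only up to
powers.

The main structural input is a theorem of Dahmani and Krishna~\cite{DK} on free products, which builds on~\cite{DL}. The
induction on free factor systems follows~\cite{DK,AGH}. We reach groups with torsion through the trees of cylinders of
Guirardel and Levitt~\cite{GL1,GL2}, and never pass to a torsion-free subgroup of an infinitely-ended group. The
reductions of conjugacy to vertex groups and to peripheral subgroups follow the lines of Pr\'eaux~\cite{Pre} and
Bumagin~\cite{Bum}; we prove the versions we need. Our argument covers one-ended groups without using~\cite{Mar}, but we
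make no claim of priority for them.

Section~2 fixes notation and collects facts on hyperbolic groups. Section~3 deals with norms, and Section~4 with the
two reductions just mentioned. In Section~5 we show that every automorphism can be taken apart by these reductions. The
algorithm is assembled in Section~6, and Section~7 draws the consequences for extensions.

\section{Hyperbolic groups and their suspensions}

Finite groups count as hyperbolic and as virtually cyclic. To \emph{compute} a set which is either empty or a coset
means to decide which is the case and, for a coset, to give one element and a finite generating set of the subgroup. We
use the following facts about a hyperbolic group $G$.

\begin{itemize}
\item[(H1)] There is a procedure which halts on a finite presentation exactly when the group is hyperbolic, and then
gives a hyperbolicity constant~\cite{Pap}. One can then solve the word and conjugacy problems and compute centralizers.
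There are finitely many conjugacy classes of finite subgroups. Virtually cyclic subgroups and normalizers of finite
subgroups are quasiconvex. A subgroup which is not virtually cyclic contains two elements whose common centralizer in
$G$ is finite. See~\cite[III.$\Gamma$]{BH}.
\item[(H2)] There is a procedure which halts on a finite subset of $G$ exactly when it generates a quasiconvex
subgroup, and then gives a quasiconvexity constant~\cite{Kap}. For such subgroups one can decide membership, and compute
presentations and intersections of cosets~\cite{KMW}.
\item[(H3)] There is a constant $K$ such that every finite symmetric set $\Sigma\subset G$ is conjugate into the ball
of radius $K+\lambda$, where $\lambda$ is the largest stable translation length of an element of
$\Sigma\cup\Sigma^2$~\cite{BF}.
\end{itemize}

Recall also that a virtually cyclic group has finite outer automorphism group.

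\begin{lemma}\label{L:qc}
Let a hyperbolic group $G$ act on a tree $T$ with finite quotient and finite edge stabilizers. Let $P\leqslant G$ be
finitely generated, and suppose that $P\cap G_v$ is finite or equal to $G_v$, for each vertex $v$. Then $P$ is
quasiconvex.
\end{lemma}

\begin{proof}
The group $P$ acts with finite quotient on a subtree $T_P$. View $G$ as a tree of spaces over $T$, with bounded edge
spaces. The edge spaces over $T_P$ are uniformly close to $P$. A geodesic joining two points of $P$ crosses, in order,
the edge spaces over a segment of $T_P$, and between two consecutive ones it stays close to a vertex space, over $v$
say. If $G_v\leqslant P$, this vertex space is uniformly close to $P$. Otherwise $v$ has finite valence in $T_P$, and the
two edge spaces are uniformly close to each other.
\end{proof}

A {\bf suspension} is a group $\Gamma$ with an epimorphism $h\colon\Gamma\to\Z$, the {\bf height}, whose kernel $G$ is
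hyperbolic. Thus
$$
\Gamma=\langle G,t\mid t^{-1}xt=\varphi(x)\ \ (x\in G)\rangle,\qquad h(t)=1,
$$
for some $\varphi\in Aut(G)$. We write $\Gamma^{(k)}=h^{-1}(k\Z)$; this is the suspension of $\varphi^k$. More generally,
a subgroup not contained in $G$ and meeting $G$ in a hyperbolic group is a suspension, after rescaling $h$.

For $a,b\in\Gamma$ and $H\leqslant\Gamma$, put
$$
\Sol_H(a,b)=\{x\in H;\ x^{-1}ax=b\},\qquad C_H(a)=\Sol_H(a,a).
$$
By Theorem~\ref{neumann}, $C_G(a)$ is quasiconvex in $G$ for every $a\in\Gamma$.

\begin{definition}
A suspension $\Gamma$ is {\bf effective} if there is an algorithm computing $\Sol_\Gamma(a,b)$ from $a,b\in\Gamma$.
\end{definition}

Every implication between algorithms proved below is uniform: the new algorithm is built explicitly from the given data
and the given algorithms.

\begin{lemma}\label{L:heights}
\begin{itemize}
\item[(i)] If $\Gamma$ is effective, one can compute $\Sol_G(a,b)$ for all $a,b\in\Gamma$.
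\item[(ii)] Suppose that one can compute $\Sol_G(a,b)$ for all $b$, and that one knows $\rho\in C_\Gamma(a)$ with
$h(\rho)\neq0$. Then one can compute $\Sol_\Gamma(a,b)$ for all $b$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $h(a)=h(b)=n$, and $n\neq0$ by (H1). Let $C=C_\Gamma(a)$. A coset $C\gamma$ meets $G$ if and only if
$h(\gamma)\in h(C)$. The subgroup $C\cap h^{-1}(n\Z)$ has finite index in $C$ and equals $C_G(a)\times\langle a\rangle$.
Projecting its Schreier generators gives generators of $C_G(a)$.

(ii) The set $\Sol_\Gamma(a,b)$ is the union of the sets $\langle\rho\rangle\,\Sol_G(a,t^jbt^{-j})\,t^j$, for
$0\leq j<|h(\rho)|$.
\end{proof}

\section{Twisted conjugacy and norms}

For $u,x\in G$ we have
\begin{equation}\label{E:twist}
x^{-1}(tu)x=t\,\varphi(x)^{-1}ux,\qquad (tu)^k=t^k\,\varphi^{k-1}(u)\cdots\varphi(u)\,u .
\end{equation}
So twisted conjugacy in $G$ is conjugacy in the coset $tG$ by elements of $G$, and taking norms is taking powers in
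$\Gamma$.

\begin{proposition}\label{P:norm}
If $\Gamma^{(k)}$ is effective for some $k\geq1$, then so is $\Gamma$.
\end{proposition}

\begin{proof}
Let $a,b\in\Gamma$; we may assume that they have the same height. If it is zero, then $\Sol_\Gamma(a,b)$ is the union of
the sets $\Sol_{\Gamma^{(k)}}(a,t^jbt^{-j})\,t^j$, for $0\leq j<k$. Suppose it is not zero. By
Lemma~\ref{L:heights}(ii) with $\rho=a$, it is enough to compute $\Sol_G(a,b)$.

This set is contained in $\Sol_G(a^k,b^k)$, which we can compute by Lemma~\ref{L:heights}(i). If the latter is empty we
are done. Otherwise, after conjugating $b$, we may assume $a^k=b^k=z$. We know generators of $F=C_G(z)$, hence also a
presentation, by Theorem~\ref{neumann} and (H2). Note that $a$ normalizes $F$, that $b\in aF$, and that
$\Sol_G(a,b)\subseteq F$.

The group $M=\langle F,a\rangle/\langle z\rangle=F\rtimes\Z/k\Z$ contains $F$ with index $k$. So it is hyperbolic, and we
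have a presentation for it. An element $x\in F$ conjugates $a$ to $b$ if and only if it does so in $M$, because
$x^{-1}ax=bz^j$ forces $j=0$ on comparing heights. By (H1) we can compute the set of all conjugators from $a$ to $b$ in
$M$, and then its intersection with the finite index subgroup $F$.
\end{proof}

\begin{corollary}\label{C:inner}
If some power of $\varphi$ is inner, then $\Gamma$ is effective.
\end{corollary}

\begin{proof}
In this case $\Gamma^{(k)}\cong G\times\Z$ for some $k$, and (H1) applies.
\end{proof}

The next lemma says that a single element detects whether a tuple has a periodic conjugacy class.

\begin{lemma}\label{L:dichotomy}
Let $\Lambda$ be a finitely generated subgroup of a suspension $\Gamma$. Then either $\Lambda$ is centralized by an
element of nonzero height, or there is $u\in\Lambda\cap G$ with $C_\Gamma(u)\leqslant G$. If $\Gamma$ is effective, one
can find an element of one of these two kinds.
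\end{lemma}

\begin{proof}
Put $N=\Lambda\cap G$, and suppose that each $u\in N$ commutes with an element of nonzero height. Then the
$G$-conjugacy class of each $u\in N$ has a finite orbit under $\varphi$.

Let $\Sigma\subset N$ be finite and symmetric. The translation lengths of $\varphi^j(s)$, for $s\in\Sigma\cup\Sigma^2$
and $j\in\Z$, are bounded. By (H3), the tuples $\varphi^j(\Sigma)$ fall into finitely many conjugacy classes. Two of
them are therefore conjugate in $G$, so $\Sigma$ is centralized by an element of nonzero height. This finishes the proof
if $\Lambda\leqslant G$.

Otherwise write $\Lambda=\langle\Sigma,\tau\rangle$, with $\Sigma\subset N$ finite and $h(\tau)\neq0$. Suppose first that
some finite subset of $N$ has finite centralizer in $G$, and include it in $\Sigma$. Then $C_\Gamma(\Sigma)$ is
finite-by-$\Z$. Take $\rho$ of nonzero height centralizing $\Sigma\cup\tau\Sigma\tau^{-1}$. The elements $\rho$ and
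$\tau^{-1}\rho\tau$ lie in $C_\Gamma(\Sigma)$ and have the same height, so their $m$-th powers agree for some $m\geq1$.
Then $\rho^m$ centralizes $\Lambda$.

If there is no such subset, then by (H1) the group $N$ is finite, or is two-ended with infinite centre. In both cases
$Aut(N)$ is finite, so a power of $\tau$ centralizes $N$, and hence $\Lambda$.

To find the element, run the two searches in parallel. In an effective suspension, the condition
$C_\Gamma(u)\leqslant G$ can be read off from generators of the centralizer.
\end{proof}

\begin{lemma}\label{L:abelian}
Let $\Gamma$ be effective, and let $A,B\leqslant\Gamma$ be finitely generated virtually abelian subgroups, given with
finite presentations. Then one can compute $A\cap gB$ for every $g\in\Gamma$.
\end{lemma}

\begin{proof}
Splitting $A$ and $B$ into cosets, we may replace them by subgroups of finite index. So assume that they are abelian.
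We look for the pairs $(a,b)\in A\times B$ with $a=gb$. Apply Lemma~\ref{L:dichotomy} to $\langle A,B\rangle$.

Suppose we find $u\in\langle A,B\rangle\cap G$ with $C_\Gamma(u)\leqslant G$. Write $u$ as a word in elements of $A$ and
$B$, and let $u'$ be obtained by replacing each letter $y$ taken from $B$ by $gyg^{-1}$. If $a=gb$, then $aua^{-1}=u'$.
All elements conjugating $u$ to $u'$ have the same height, which we can compute. This determines $h(a)$ and $h(b)$, and
the problem becomes the intersection of a coset of $A\cap G$ with a coset of $B\cap G$. These subgroups of $G$ are
abelian, hence virtually cyclic, so (H2) applies.

Suppose instead that we find $\rho$ of height $n\neq0$ centralizing $A$ and $B$. Passing again to finite index, assume
that $n$ divides all heights in $A$ and $B$. We may assume that it divides $h(g)$, since otherwise there is no solution.
For $y\in\Gamma^{(|n|)}$ put $\pi(y)=y\rho^{-h(y)/n}\in G$. The map $\pi$ is a homomorphism on $A$ and on $B$, and
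$$
a=gb\quad\Longleftrightarrow\quad h(a)=h(g)+h(b)\ \mbox{ and }\ \pi(a)=\pi(g)\pi(b).
$$
We compute $\pi(A)\cap\pi(g)\pi(B)$ by (H2). What remains is a linear system in the abelian group $A\times B$.
\end{proof}

\section{Invariant trees and peripheral subgroups}

The following lemma controls the edges fixed by an element.

\begin{lemma}\label{L:edges}
Let $\Gamma$ be a suspension, $a\in\Gamma$, and let $D=\langle C,\tau\rangle$, where $C\leqslant G$ is virtually cyclic
and $\tau$ is an element of height $1$ normalizing $C$. Then $\{x\in G;\ x^{-1}ax\in D\}$ is a finite union of double
cosets $C_G(a)\,x\,C$. If $\Gamma$ is effective, one can compute a finite set meeting all of them.
\end{lemma}

\begin{proof}
Put $F=C_G(a)$. The element $b=x^{-1}ax$ lies in $\tau^{h(a)}C$, and it determines $Fx$. So the statement follows from
Lemma~\ref{L:heights}(i) when $C$ is finite.

Otherwise, choose an infinite cyclic subgroup $\langle c\rangle\leqslant C$ which is normal in $D$. If $b$ inverts $c$,
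then $c^{-j}bc^j=bc^{2j}$. So the elements of $\tau^{h(a)}C$ inverting $c$ form finitely many
$\langle c\rangle$-conjugacy classes, and we argue as before.

If $b$ commutes with $c$, then $xc^nx^{-1}\in F$ for all $n$. Let $\delta$ be a hyperbolicity constant of $G$, and let
$F$ be $q$-quasiconvex. There is a computable constant $K$, depending on $c$ but not on $x$ or $n$, such that a geodesic
from $xc^{-n}$ to $xc^n$ passes within $K$ of $x$. Its endpoints are at distance $|x|$ from $xc^{-n}x^{-1}$ and
$xc^nx^{-1}$. Taking $n$ large and using thinness of quadrilaterals, we get $d(x,F)\leq K+2\delta+q$. Hence $Fx$ meets the
ball of this radius. If $\Gamma$ is effective, $q$ is computable by Lemma~\ref{L:heights}(i) and (H2), and we can test
each element of the ball.
\end{proof}

\begin{definition}
An {\bf elementary splitting} of a suspension $\Gamma$ is an action without inversions on a tree $T$ such that $T/G$ is
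finite, $\Gamma$ acts trivially on $T/G$, the groups $G_v$ are hyperbolic, and the groups $G_e$ are virtually cyclic.
\end{definition}

In an elementary splitting, all stabilizers $\Gamma_v$ and $\Gamma_e$ are mapped onto $\Z$ by $h$, so they are
suspensions. The groups $\Gamma_e$ are virtually abelian. The splitting is given to us as a finite graph of groups.
Membership of the edge groups in the vertex groups is decidable by (H2), so we can compute reduced forms. Thus we can
compute geodesics in $T$, and find a fixed vertex or a fundamental segment of the axis of any element.

\begin{proposition}\label{P:tree}
If $\Gamma$ has an elementary splitting in which every $\Gamma_v$ is effective, then $\Gamma$ is effective.
\end{proposition}

\begin{proof}
Let $a,b\in\Gamma$. We may assume that they have the same height and the same translation length $\ell$ on $T$.

Suppose first that $\ell>0$. Orient both axes in the direction of translation. Fix an oriented edge $e$ on the axis of
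$b$, and consecutive oriented edges $e_1,\ldots,e_\ell$ on the axis of $a$. After left multiplication by a power of $a$,
every element of $\Sol_\Gamma(a,b)$ sends $e$ to some $e_i$. So it is enough to compute, for each $i$, the set $S_i$ of
solutions $\gamma$ with $\gamma e=e_i$.

Such a $\gamma$ sends the edge path $f_0=e,\ldots,f_\ell=be$ to the edge path $f'_0=e_i,\ldots,f'_\ell=ae_i$. Let $U_j$
be the set of all elements of $\Gamma$ sending $f_m$ to $f'_m$ for $m\leq j$. It is empty or a coset $\gamma_jD_j$, where
$D_j$ is the pointwise stabilizer of $f_0,\ldots,f_j$. We know $U_0$. Suppose that we know $U_j\neq\emptyset$, and let
$v$ be the vertex between $f_j$ and $f_{j+1}$. If $\gamma_j^{-1}f'_{j+1}$ is not in the $\Gamma_v$-orbit of $f_{j+1}$,
then $U_{j+1}=\emptyset$. If it equals $gf_{j+1}$ with $g\in\Gamma_v$, then
$$
U_{j+1}=\gamma_j\,(D_j\cap g\Gamma_{f_{j+1}}),
$$
which we compute by Lemma~\ref{L:abelian} in $\Gamma_v$. In this way we reach $U_\ell$. If it is not empty, put
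$c=b^{-1}\gamma_\ell^{-1}a\gamma_\ell\in\Gamma_e$. For $d\in D_\ell$, we have $\gamma_\ell d\in S_i$ if and only if
$cd=b^{-1}db$. The maps $d\mapsto d$ and $d\mapsto b^{-1}db$ are homomorphisms from $D_\ell$ to $\Gamma_e$. Both groups
are virtually abelian, so this equation reduces to finitely many linear systems, and we obtain $S_i$.

Now suppose that $\ell=0$. Let $T^a$ be the subtree fixed by $a$, and $Z=C_G(a)$. By Lemma~\ref{L:edges} applied to
$\Gamma$, the quotient $T^a/Z$ is finite. By the same lemma applied to $\Gamma_x$, for a vertex $x\in T^a$, we can list
finitely many edges representing all $Z_x$-orbits of edges of $T^a$ at $x$. Here $Z_x=C_{G_x}(a)$ has computable
generators.

Given a vertex $y$ fixed by an element $a'$, we can also decide whether some element of $\Sol_G(a,a')$ sends $y$ to $x$,
and find one. Indeed, choose $g\in G$ with $gy=x$, if there is one, and test whether $a$ and $ga'g^{-1}$ are conjugate by
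an element of $G_x$. Taking $a'=a$, we can decide whether two vertices of $T^a$ lie in the same $Z$-orbit.

Start with a list $X$ consisting of one vertex of $T^a$. For each $x\in X$, and each listed edge $[x,y]$, either find
$z\in Z$ with $zy\in X$, or add $y$ to $X$ if there is no such $z$. The process stops because $T^a/Z$ is finite. Let $Z'$
be generated by the elements $z$ found and the groups $Z_x$, for $x\in X$. The set $Z'X$ is closed under adjacency in
$T^a$, so it contains every vertex of $T^a$. Since $X$ contains no two vertices in the same $Z$-orbit, $Z'=Z$. Finally,
choose a vertex $y$ fixed by $b$. Every element of $\Sol_G(a,b)$ sends $y$ into $T^a=ZX$, so this set is nonempty if and
only if one of its elements sends $y$ into $X$. We have thus computed $\Sol_G(a,b)$.

If $h(a)\neq0$, we conclude by Lemma~\ref{L:heights}(ii). If $h(a)=0$ and $a$ fixes an edge $e$, we conclude in the same
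way: $Out(G_e)$ is finite, so $G_e$ is centralized by an element of nonzero height, which we can find by a search. In
the remaining case $T^a$ is a single vertex $x$. If $y$ is not in the orbit of $x$, there is no solution. Otherwise take
$g$ with $gy=x$; then $\Sol_\Gamma(a,b)=\Sol_{\Gamma_x}(a,gbg^{-1})\,g$.
\end{proof}

We turn to relative hyperbolicity. Let $\Gamma_1,\ldots,\Gamma_n$ be finitely generated infinite subgroups of $\Gamma$,
and choose a finite generating set of $\Gamma$ containing one for each $\Gamma_i$. The {\bf cusped space} $X$
of~\cite{GM} is obtained from the Cayley graph by attaching a horoball to each coset $g\Gamma_i$. Its vertices are the
pairs $(x,m)\in g\Gamma_i\times\mathbb N$, and $m$ is called the depth. There are edges from $(x,m)$ to $(x,m+1)$, and
from $(x,m)$ to $(y,m)$ when $0<d_{\Gamma_i}(x,y)\leq2^m$. The group $\Gamma$ is hyperbolic relative to the $\Gamma_i$ if
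and only if $X$ is hyperbolic~\cite{GM}. The graph $X$ is locally finite, and its balls can be constructed using the
word problem in $\Gamma$.

\begin{lemma}[compare~\cite{Dah2}]\label{L:delta}
There is a procedure which halts exactly when $X$ is hyperbolic, and then gives a hyperbolicity constant.
\end{lemma}

\begin{proof}
Horoballs are hyperbolic with a universal constant, and become simply connected when their loops of length at most $5$
are filled~\cite{GM}. So $X$ becomes simply connected when we fill its loops of length at most $L$, where $L$ is
computed from a finite presentation of $\Gamma$. By Gromov's Cartan--Hadamard theorem, in the explicit form
of~\cite[Appendix]{Cou}, there is a computable $r=r(\delta,L)$ such that $X$ is $300\delta$-hyperbolic as soon as all its
balls of radius $r$ are $\delta$-hyperbolic. Balls centred at depth greater than $3r$ are isometric to balls in a
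horoball, and the other vertices form finitely many orbits. We test the condition for larger and larger values of
$\delta$.
\end{proof}

\begin{proposition}\label{P:cusp}
Suppose that the suspension $\Gamma$ is hyperbolic relative to subgroups $\Gamma_1,\ldots,\Gamma_n$ not contained in $G$,
with $n\geq0$. If each $\Gamma_i\cap G$ is quasiconvex in $G$ and each $\Gamma_i$ is effective, then $\Gamma$ is
effective.
\end{proposition}

\begin{proof}
Find $\delta$ such that triangles in $X$ are $\delta$-slim. Let $a,b\in\Gamma$, let $L$ bound their lengths, and put
$D=3L+4\delta$. Suppose that $\gamma^{-1}a\gamma=b$, and take a geodesic from $1$ to $\gamma$ in $X$. The element $a$
moves both endpoints at most $L$. By thinness of quadrilaterals, it moves every point of the geodesic at most $D$.

Let $1=g_0,g_1,\ldots,g_m=\gamma$ be the vertices of depth zero on the geodesic. Put $a_j=g_j^{-1}ag_j$ and
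$\gamma_j=g_{j-1}^{-1}g_j$. Then $d_X(1,a_j)\leq D$. Between $g_{j-1}$ and $g_j$ the geodesic is a single edge, or it runs
inside the horoball over some $g_{j-1}\Gamma_i$. If it reaches a depth greater than $D$, then $a$ preserves this
horoball, so $a_{j-1}$, $a_j$ and $\gamma_j$ all lie in $\Gamma_i$. If it does not, and $l$ is its length, then
$d_{\Gamma_i}(1,\gamma_j)\leq2^Dl$. Hence $l\leq2(D+\log_2l)+3$, which bounds $l$ by a computable number $R\geq D$.

Let $B$ be the finite set of elements of $\Gamma$ at distance at most $R$ from $1$ in $X$. We build a finite labelled
graph with vertex set $B$. For $a',a'',g\in B$ with $g^{-1}a'g=a''$, draw an edge from $a'$ to $a''$ labelled $g$. For
each $i$, and $a',a''\in B\cap\Gamma_i$ conjugate in $\Gamma_i$, draw an edge labelled by one conjugator in $\Gamma_i$.
At each $a'\in B\cap\Gamma_i$, draw loops labelled by generators of $C_{\Gamma_i}(a')$. This can be done because
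$\Gamma_i$ is effective and, by (H2), has decidable membership problem in $\Gamma$.

By the previous paragraph, $\Sol_\Gamma(a,b)$ is the set of labels of paths from $a$ to $b$. So it is nonempty exactly
when $a$ and $b$ lie in the same component, and $C_\Gamma(a)$ is the image of the fundamental group of the graph based at
$a$.
\end{proof}

\section{Decomposing a suspension}

This section contains no algorithms. We show that the three cases treated so far are enough.

\begin{definition}\label{D:dec}
The class of {\bf decomposable} suspensions is the smallest class containing every $\Gamma$ for which, for some $k\geq1$,
one of the following holds:
\begin{itemize}
\item[(D1)] $\varphi^k$ is inner;
\item[(D2)] $\Gamma^{(k)}$ has an elementary splitting with decomposable vertex groups;
\item[(D3)] $\Gamma^{(k)}$ is hyperbolic relative to finitely many decomposable suspensions $\Gamma_i$, possibly none,
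with $\Gamma_i\not\leqslant G$ and $\Gamma_i\cap G$ quasiconvex in $G$.
\end{itemize}
A hyperbolic group is {\bf good} if the suspensions of all its automorphisms are decomposable.
\end{definition}

If some $\Gamma^{(k)}$ is decomposable, so is $\Gamma$. We may therefore pass to powers freely. In particular, when
$\Gamma$ acts on a tree and $G$ has finitely many orbits of edges, we may assume that $\Gamma$ acts trivially on the
quotient by $G$. Virtually cyclic groups are good, by (D1).

We recall some terminology. A decomposition $H=B_1*\cdots*B_p*F_q$, with the $B_j$ nontrivial and $F_q$ free of rank $q$,
defines a {\bf free factor system}: the set of conjugacy classes of the $B_j$. It is {\bf proper} unless $(p,q)=(1,0)$.
These systems are ordered by inclusion up to conjugacy, and the chains above a given one are finite. By Kurosh's theorem,
a subgroup of $H$ is a free product of nontrivial subgroups of conjugates of the $B_j$ and a free group. Its {\bf Kurosh
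rank} is the number of the former plus the rank of the latter. An automorphism preserving the system is {\bf fully
irreducible} if none of its powers preserves a larger proper system. If $(p,q)$ is $(2,0)$ or $(1,1)$, then the
Bass--Serre tree of the one-edge splitting $B_1*B_2$ or $B_1*_{\{1\}}$ is invariant under all automorphisms preserving
the system. In the other cases we have the following result.

\begin{theorem}[Dahmani, Krishna~\cite{DK}]\label{T:DK}
Let $H=B_1*\cdots*B_p*F_q$ be finitely generated, with $p+q\geq2$ and $(p,q)\neq(2,0),(1,1)$, and let $\alpha$ be fully
irreducible. There is a finite malnormal family of nontrivial subgroups $P_i$, of Kurosh rank less than $p+q$, such that
each $B_j$ is conjugate into some $P_i$ and the following holds. For some $k\geq1$, the automorphism $\alpha^k$ preserves
the conjugacy class of each $P_i$, and $H\rtimes_{\alpha^k}\Z$ is hyperbolic relative to the normalizers of the $P_i$.
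\end{theorem}

The $P_i$ are the maximal subgroups of relatively polynomial growth; see also~\cite{AGH}. They are the point stabilizers
of an $\mathbb R$-tree with trivial arc stabilizers, and for the bound on their Kurosh rank see~\cite{Hor}. The factors
$B_j$ may have torsion.

To apply this theorem to splittings over nontrivial finite groups, we use the following structure.

\begin{definition}
Let $\Gamma$ be a group with an epimorphism onto $\Z$, with kernel $G$. A {\bf cylinder splitting} is an action of
$\Gamma$ on a bipartite tree $\mathcal T$, preserving the vertex sets $V_0$ and $V_1$, such that $\mathcal T/G$ is finite
and:
\begin{itemize}
\item[(a)] for $v\in V_0$, the group $G_v$ is hyperbolic and good;
\item[(b)] for $Y\in V_1$, there is a finite group $E_Y\leqslant G_Y$, normal in $\Gamma_Y$ and fixing all edges at $Y$,
such that
$$
G_Y/E_Y=A_1*\cdots*A_r*F_s.
$$
Here $A_i=G_{e_i}/E_Y$, for representatives $e_1,\ldots,e_r$ of the $G_Y$-orbits of edges at $Y$. The $A_i$ are
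nontrivial and finitely generated, and $s$ is finite.
\end{itemize}
We put $\kappa(Y)=r+s$. The {\bf complexity} of the splitting is the multiset of the numbers $\kappa(Y)$, with one entry
for each $G$-orbit in $V_1$.
\end{definition}

Complexities are well ordered by the multiset order, in which replacing an entry by finitely many smaller ones is a
decrease.

Replace each $Y$ by the Bass--Serre tree of the free product in (b), and collapse the edges of $\mathcal T$. This gives a
$G$-tree $T$ with finite quotient and finite edge stabilizers, whose infinite vertex stabilizers are among the $G_v$,
for $v\in V_0$. In particular $G$ is hyperbolic, and $\Gamma$ is a suspension.

\begin{proposition}\label{P:cylinders}
A suspension with a cylinder splitting is decomposable.
\end{proposition}

\begin{proof}
We argue by induction on the complexity. Suppose that $\kappa(Y)\leq1$ for all $Y$. If some $Y$ has $r=0$, then
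$\mathcal T$ is a point and $G$ is virtually cyclic. Otherwise every $Y\in V_1$ is a leaf, so $V_0$ is a single vertex
$v$ and $G=G_v$. In both cases $G$ is good.

So fix $Y$ with $\kappa(Y)\geq2$, and put $H=G_Y/E_Y$. After passing to a power, $\Gamma_Y/E_Y=H\rtimes_\alpha\Z$, where
$\alpha$ preserves the free factor system defined by the $A_i$. Choose a system containing this one which is maximal
among the proper systems invariant under a power of $\alpha$, and write it as $H=B_1*\cdots*B_p*F_q$. Then $p+q\geq2$.
Passing to a further power, $\alpha$ preserves each class $[B_j]$ and is fully irreducible. Writing $\kappa$ for the
Kurosh rank with respect to the $A_i$, we have
\begin{equation}\label{E:rank}
\kappa(Y)=\kappa(B_1)+\cdots+\kappa(B_p)+q,\qquad\kappa(B_j)\geq1.
\end{equation}

We now define a family $\mathcal P$ of subgroups of $H$, and a graph $K_Y$ on which $\Gamma_Y/E_Y$ acts.

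\emph{Case 1: $(p,q)=(2,0)$ or $(1,1)$.} Let $\mathcal P$ consist of the conjugates of the $B_j$, and let $K_Y$ be the
invariant Bass--Serre tree.

\emph{Case 2: otherwise.} Pass to the power given by Theorem~\ref{T:DK}, and let $\mathcal P$ consist of the conjugates
of the $P_i$. By Bowditch's description of relative hyperbolicity~\cite{Bow2}, the group $\Gamma_Y/E_Y$ acts on a
connected, fine, hyperbolic graph $K_Y$, with finite edge stabilizers and finitely many orbits of edges. Its infinite
vertex stabilizers are the normalizers of the members of $\mathcal P$.

In both cases we identify $\mathcal P$ with an invariant set of vertices of $K_Y$. The edges of $\mathcal T$ at $Y$
correspond bijectively to the conjugates of the $A_i$. By malnormality, each such conjugate lies in exactly one member of
$\mathcal P$ and meets the others trivially. This gives a $\Gamma_Y$-equivariant map $e\mapsto P(e)\in\mathcal P$.

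We claim that $\kappa(P)<\kappa(Y)$ for all $P\in\mathcal P$. In Case~1 this follows from~(\ref{E:rank}). In Case~2,
malnormality shows that $P$ is a free product of conjugates of the $B_j$, one for each $j$ in some set $J$, and a free
group of some rank $q'$. As $|J|+q'<p+q$, we get
$$
\kappa(P)=\sum_{j\in J}(\kappa(B_j)-1)+|J|+q'<\sum_{j=1}^p(\kappa(B_j)-1)+p+q=\kappa(Y).
$$

Let $\mathcal T'$ be the forest obtained from $\mathcal T$ by replacing $Y$ with the set $\mathcal P$, attaching each edge
$e$ at $Y$ to $P(e)$, and doing the same, equivariantly, along the orbit of $Y$. The new vertices are declared to be of
type $V_1$. Let $C$ be a component of $\mathcal T'$. Its stabilizer $\Gamma_C$ contains the stabilizer of a new vertex, so
it contains elements of nonzero height. The action of $\Gamma_C$ on $C$ is a cylinder splitting: condition (b) at a new
vertex $P$ is the Kurosh decomposition of $P$. Two vertices of $C$ in the same $G$-orbit are in the same $G_C$-orbit. So,
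by the claim, this splitting has smaller complexity, and $\Gamma_C$ is decomposable by induction.

Now take a copy of $K_Y$ for each vertex in the orbit of $Y$. Identify two vertices of these copies when they are new
vertices in the same component of $\mathcal T'$. Call the resulting $\Gamma$-graph $K$. It is connected. Since
$\mathcal T$ is a tree, the copies are glued along cut vertices in a tree-like way, so every embedded circuit of $K$ lies
in a single copy. The stabilizer of the vertex of $K$ defined by a component $C$ is $\Gamma_C$.

In Case~1, $K$ is a tree on which $G$ acts with finite quotient and finite edge stabilizers. After passing to a power it
is an elementary splitting with vertex groups $\Gamma_C$, and (D2) holds.

In Case~2, $K$ is fine and hyperbolic, and $\Gamma$ acts on it with finite edge stabilizers and finitely many orbits of
edges. So $\Gamma$ is hyperbolic relative to representatives of the finitely generated groups $\Gamma_C$. (This is a
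simple instance of the combination theorem of~\cite{Dah1}.) It remains to see that $G_C$ is quasiconvex in $G$. Let
$v\in V_0$. If $v\in C$, then $G_v\leqslant G_C$. Otherwise $G_C\cap G_v$ fixes two distinct vertices of $K$, and so it is
finite. Lemma~\ref{L:qc}, applied to the tree $T$ described before the statement, shows that $G_C$ is quasiconvex. So
(D3) holds.
\end{proof}

By Dunwoody's theorem~\cite{Dun}, a hyperbolic group $G$ acts on a tree $T_0$ with finite quotient and finite edge
stabilizers, whose vertex stabilizers are finite or one-ended hyperbolic groups.

\begin{proposition}\label{P:ends}
If the vertex stabilizers of $T_0$ are good, then $G$ is good. In particular, finitely generated virtually free groups
are good.
\end{proposition}

\begin{proof}
We use induction on the number of orbits of edges of $T_0$, which we may assume to be positive. Let $m$ be the least
order of an edge stabilizer, and let $T$ be obtained by collapsing all edges whose stabilizer is larger. The vertex
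stabilizers of $T$ are good by induction. Let $V_0$ be the set of vertices of $T$ whose stabilizer has order greater than
$m$. Each such stabilizer fixes only one vertex of $T$.

We first show that $Aut(G)$ permutes the groups $G_v$, for $v\in V_0$. Let $S$ be any $G$-tree with edge stabilizers of
order $m$, and consider the subtree of $T_0$ collapsed to $v$. Its vertex stabilizers are finite or one-ended, and have
order greater than $m$, so each of them fixes a unique vertex of $S$. Adjacent ones share a subgroup of order greater
than $m$, so they all fix the same vertex. Hence $G_v$ fixes it too. Taking for $S$ the tree $T$ with the action twisted
by $\varphi^{\pm1}$, we get $\varphi(G_v)\leqslant G_{v'}$ and $\varphi^{-1}(G_{v'})\leqslant G_{v''}$ for some
$v',v''\in V_0$. Then $v''=v$ and $\varphi(G_v)=G_{v'}$.

Let $V_1$ be the set of all subgroups of $G$ of order $m$. Join $E\in V_1$ to $v\in V_0$ when $E\leqslant G_v$. Any
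suspension $\Gamma$ of $G$ acts by conjugation on the resulting graph $\mathcal T$. The fixed subtrees $T^E$ are nonempty,
each edge of $T$ lies in exactly one of them, and two of them meet in at most one vertex, which belongs to $V_0$. Hence
$\mathcal T$ is a tree. The quotient $\mathcal T/G$ is finite, because $G$ and the $G_v$ have finitely many conjugacy
classes of finite subgroups.

The stabilizer in $G$ of $E\in V_1$ is $N_G(E)$. The group $N_G(E)/E$ acts on $T^E$ with trivial edge stabilizers. The
quotient is finite, since an element of $G$ sending an edge of $T^E$ to another one normalizes $E$. The vertex
stabilizers are trivial, or are the finitely generated groups $N_{G_v}(E)/E$ with $v\in V_0\cap T^E$. Thus $\mathcal T$
satisfies the definition of a cylinder splitting, except that some factors $A_i$ may be trivial.

The edges of $\mathcal T$ giving trivial factors have stabilizer of order $m$ in $G$. Collapse all the other edges. After
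passing to a power, we get an elementary splitting of $\Gamma$. Each of its vertex groups has a cylinder splitting, namely
the subtree that was collapsed. By Proposition~\ref{P:cylinders} and (D2), $\Gamma$ is decomposable.
\end{proof}

\begin{theorem}\label{T:dec}
Every suspension is decomposable.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:ends}, we may assume that $G$ is one-ended.

Suppose that $G$ is not virtually a closed surface group. Then Bowditch's JSJ tree~\cite{Bow1} is invariant under
$Aut(G)$, so $\Gamma$ acts on it. The action of $G$ has finite quotient, two-ended edge stabilizers and quasiconvex vertex
stabilizers. After passing to a power, this is an elementary splitting. Each $G_v$ is two-ended, hanging Fuchsian, or
rigid. In the first two cases it is virtually free, hence good. In the third, the image of $\Gamma_v$ in $Out(G_v)$ is
finite~\cite[Section~5]{Lev}, so $\Gamma_v$ satisfies (D1). Hence (D2) holds.

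Finally, suppose that $G$ has a finite index subgroup $G_0$ which is the fundamental group of a closed orientable
surface. We can take $G_0$ characteristic. Passing to a power, assume that $\varphi$ acts trivially on $G/G_0$ and induces
an orientation preserving mapping class $f$. We use the Nielsen--Thurston classification, for which see~\cite{FM}.

If $f$ is pseudo-Anosov, then $G_0\rtimes\Z$ is hyperbolic by Thurston's theorem. So is $\Gamma$, and (D3) holds.

If $f$ is periodic, some power of $\varphi$, composed with an inner automorphism, is an automorphism $\psi$ which is the
identity on $G_0$ and on $G/G_0$. For $g\in G$, the element $g^{-1}\psi(g)$ lies in the centre of $G_0$, which is trivial.
So (D1) holds.

Otherwise the canonical reduction system of $f$ is nonempty. The image of $\Gamma$ in $Out(G_0)$ centralizes $f$, so it
preserves this system, and $\Gamma$ acts on the dual tree. Subdivide it to avoid inversions. The edge stabilizers in $G$
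are two-ended, and the vertex stabilizers are finitely generated and virtually free. So (D2) holds.
\end{proof}

\section{The twisted conjugacy problem for hyperbolic groups}

\begin{theorem}\label{T:effective}
There is an algorithm which, given a finite presentation of a hyperbolic group $G$, an automorphism $\varphi$ and elements
$a,b$ of the suspension $\Gamma$, computes $\Sol_\Gamma(a,b)$.
\end{theorem}

\begin{proof}
A proof that $\Gamma$ is decomposable can be recorded in a finite rooted tree. Each node carries a suspension, an integer
$k$, and data for one of the three conditions in Definition~\ref{D:dec}. Its children carry the smaller suspensions
involved. We describe the data, and check that their correctness can be confirmed by a procedure which halts exactly when
they are correct.

For (D1), the datum is an element of $G$ inducing $\varphi^k$.

For (D2), it is a finite graph of suspensions with height preserving edge maps, together with mutually inverse height
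preserving isomorphisms between its fundamental group and $\Gamma^{(k)}$. The stable letters have height zero. We confirm
by (H1) that the kernels at the vertices are hyperbolic, and by a search that the kernels at the edges are virtually
cyclic. To confirm that an edge map is injective, we compute a presentation of the image of the edge kernel by (H2), and
search for an inverse homomorphism. The remaining conditions are finitely many equalities in finitely presented groups.

For (D3), the data are generators of the groups $\Gamma_i\cap G$, and an element of nonzero height normalizing each of
them and generating $\Gamma_i$ with it. Quasiconvexity is confirmed by (H2), which also provides presentations. Relative
hyperbolicity is confirmed by Lemma~\ref{L:delta}.

We enumerate all such finite records for $\Gamma$ and run these procedures in parallel. By Theorem~\ref{T:dec}, some record
is eventually confirmed. We then work from its leaves to its root. At each node, Corollary~\ref{C:inner},
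Proposition~\ref{P:tree} or Proposition~\ref{P:cusp} gives an algorithm for the subgroup of index $k$, and
Proposition~\ref{P:norm} gives one for the suspension itself.
\end{proof}

\begin{theorem}\label{tcp}
The twisted conjugacy problem is solvable in every hyperbolic group $G$. Moreover, one can compute a finite generating
set of the fixed subgroup of any $\varphi\in Aut(G)$.
\end{theorem}

\begin{proof}
By~(\ref{E:twist}), the set of elements $x\in G$ with $v=\varphi(x)^{-1}ux$ is $\Sol_G(tu,tv)$, and the fixed subgroup of
$\varphi$ is $C_G(t)$. Both are computable by Theorem~\ref{T:effective} and Lemma~\ref{L:heights}(i).
\end{proof}

Since the decomposition is found by exhaustive search, the proof gives no bound on the running time.

\section{The conjugacy problem for some extensions of hyperbolic groups}

\begin{theorem}\label{cp}
For every hyperbolic group $G$ and every $\varphi\in Aut(G)$, the conjugacy problem and the simultaneous conjugacy problem
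are solvable in $G\rtimes_\varphi\Z$, and centralizers of elements are finitely generated and computable.
\end{theorem}

\begin{proof}
Only the simultaneous problem is not contained in Theorem~\ref{T:effective}. Let $(a_1,\ldots,a_n)$ and
$(b_1,\ldots,b_n)$ be given, and apply Lemma~\ref{L:dichotomy} to $\langle a_1,\ldots,a_n\rangle$.

If we find a centralizing element $\rho$ of nonzero height, it is enough to look for conjugators of height between $0$
and $|h(\rho)|-1$. If we find $u=W(a_1,\ldots,a_n)\in G$ with $C_\Gamma(u)\leqslant G$, then any conjugator lies in
$\Sol_\Gamma(u,W(b_1,\ldots,b_n))$, and this determines its height. So there are finitely many heights $j$ to consider.

A conjugator of height $j$ exists if and only if the sets $\Sol_G(a_i,t^jb_it^{-j})$ have a common element. They are
computable, and each is empty or a coset of a quasiconvex subgroup. So this is decidable by (H2).
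\end{proof}

\begin{corollary}
Let $1\to G\to E\to H\to1$ be exact, with $G$ hyperbolic and $H$ torsion-free hyperbolic. Then $E$ has solvable conjugacy
problem if and only if the subgroup $A\leqslant Aut(G)$ induced by $E$ is orbit decidable. This is the case whenever the
image of $A$ in $Out(G)$ is virtually cyclic.
\end{corollary}

\begin{proof}
The first statement follows from Theorems~\ref{ses} and~\ref{tcp}. For the second, write $A$ as a finite union of cosets
$\langle Inn(G),\varphi\rangle\,\alpha_i$. Some element of $A$ sends $u$ to a conjugate of $v$ if and only if some
$\alpha_i(u)$ is conjugate to $v$ in $G\rtimes_\varphi\Z$. This is decidable by Theorem~\ref{cp}.
\end{proof}

\end{document}
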